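\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\ve}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\MM}{\mathcal M}
\newcommand{\KK}{\mathcal K}
\newcommand{\CC}{\mathcal C}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title{Extinction of solitons of gKdV equations in a random medium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35Q53, 35B40; Secondary 35R60, 37K40}
\keywords{gKdV equations, soliton dynamics, random medium, Liouville theorem}

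\begin{document}

\begin{abstract}
We consider the subcritical gKdV equation with a variable coefficient
$$
u_t+(u_{xx}+a(\ve t)u^m)_x=0\quad\hbox{in }\R_t\times\R_x,\qquad m=2,3\hbox{ or }4,
$$
the classical model for long waves in a channel of variable depth. It is known that a slow, monotone change of the medium takes a small amount of radiation from a soliton. We prove that in a random medium these losses accumulate until no soliton is left. More precisely, let $a(\cdot)$ be a bounded, stationary and ergodic random function of alloy type, whose coupling constants have conditional densities. Then, almost surely, \emph{every} $H^1$ solution satisfies
$$
\lim_{t\to+\infty}\|u(t)\|_{L^2(x>\beta t)}=0\quad\hbox{for all }\beta>0.
$$
There is no restriction on the size of the solution, on the strength of the disorder, or on $\ve>0$. The main step is a Liouville theorem for large data, which does not require stationarity: almost every medium admits no nonzero solution that travels to the right without radiation at both ends of time. Neither integrability nor modulation theory is used.
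\end{abstract}

\maketitle

\section{Introduction and Main Results}

This work concerns the final fate of solitons of generalized Korteweg-de Vries (gKdV) equations in a medium that never stops varying. The equation under study is
\be\label{aKdV0}
u_t+(u_{xx}+a(\ve t)u^m)_x=0\quad\hbox{in }\R_t\times\R_x,\qquad m=2,3\hbox{ or }4,
\ee
where $u$ is real valued, $\ve>0$, and the function $a(\cdot)$ describes the medium.

Up to a change of the evolution variable, (\ref{aKdV0}) is the model for a channel of variable depth analyzed by Karpman-Maslov, Kaup-Newell, Ko-Kuehl and Grimshaw \cite{KM,KN,KK,Gr}; see \cite[Section 1.1]{Mu1} for its history. In that context $t$ measures the distance along the channel, and $a$ is determined by the local depth. The mass $\int u^2$ is conserved, and the energy is not. The formal computations in those papers show that a solitary wave adapts to the depth and leaves a tail behind it.

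When $a\equiv1$, the equation has the \emph{solitons}
$$
Q_c(x-x_0-ct),\qquad Q_c(s)=c^{\frac1{m-1}}Q(\sqrt c\,s),\qquad Q''-Q+Q^m=0,\qquad c>0 .
$$
They move to the right, while linear waves move to the left. Accordingly, the regions $x>\beta t$ with $\beta>0$ are the ones in which solitons are observed and their asymptotic stability is proved \cite{PW,MM1,MM2}.

\subsection*{Known results on the dynamics}
Rigorous descriptions of a KdV or mKdV soliton in a slowly varying potential, on long but finite time intervals, were given by Dejak-Sigal, Dejak-Jonsson and Holmer \cite{DS,DJ,H}. Mu\~noz obtained a description for all time when the medium makes a single slow transition, and he showed that the passage is inelastic.

\begin{thm}[Inelastic passage through a slow transition, \cite{Mu1,Mu2,Mu3}]\label{TMu}
Consider $u_t+(u_{xx}-\lambda u+a(\ve x)u^m)_x=0$, $m=2,3,4$, where $a$ increases from $1$ to $2$ and satisfies the regularity and flatness hypotheses of \cite{Mu3}. Let $\lambda\in(0,1)$ differ from one threshold value, and let $\ve$ be small. Then the solution that is a pure soliton of scaling $1$ at $t=-\infty$ is, for large $t$, the sum of a soliton and a defect $w^+(t)$, with
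$$
K^{-1}\ve^{1+\frac1{50}}\le\liminf_{t\to+\infty}\|w^+(t)\|_{H^1}\le\limsup_{t\to+\infty}\|w^+(t)\|_{H^1}\le K\ve^{1/2}.
$$
\end{thm}

As noted in \cite{Mu1}, the existence and stability parts of that analysis apply to (\ref{aKdV0}) as well. Thus a soliton survives one transition, at a price. A real bottom consists of an endless, irregular succession of transitions, and one would like to know whether anything survives all of them.

The available answers are perturbative. Garnier \cite{Ga} used inverse scattering and diffusion approximation to derive effective laws for a KdV soliton under weak random perturbations. Mei and Li \cite{ML} derived an effective equation for the attenuation of solitary waves over a randomly rough seabed. For KdV with a small noise of size $\epsilon$, white in time, de Bouard-Debussche, Westdorp-Hupkes and Holmer-Zhang \cite{dBD,WH,HZ} follow a modulated soliton up to times of order at most $\epsilon^{-2}$. Modulation arguments stop when the emitted radiation ceases to be small. After that, the radiation might form new solitons, or the solution might settle on a pulsating wave adapted to the medium. Excluding such waves requires a Liouville theorem for large solutions. Even for $a\equiv1$, the classical theorems of this kind assume closeness to solitons, or rely on integrability \cite{MM1,Fr}.

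\subsection*{Setting and hypotheses on $a(\cdot)$}
We use the alloy model, familiar from the theory of random Schr\"odinger operators. Fix $B>0$, an integer $q\ge1$, and a piecewise $C^1$ function $\varphi$, supported in $[0,q]$ and not almost everywhere zero. Finitely many jumps are allowed. Put
\be\label{alloy}
a(t)=a_\om(t):=\sum_{n\in\Z}\om_n\,\varphi(t-n),\qquad \om=(\om_n)_{n\in\Z}\in\Omega:=[-B,B]^{\Z}.
\ee
Let $\PP$ be a Borel probability measure on the compact space $\Omega$. We consider two hypotheses.
\begin{itemize}
\item[(H1)] For each finite $J\subset\Z$, the conditional law of $(\om_n)_{n\in J}$, given the other coordinates, is almost surely absolutely continuous with respect to Lebesgue measure.
\item[(H2)] $\PP$ is invariant and ergodic under the shift $(\tau\om)_n:=\om_{n+1}$.
\end{itemize}
Both hold if the $\om_n$ are independent with a common density. For instance, take $\sum_n\varphi(\cdot-n)\equiv1$ and $\om_n$ uniform on $[1-\kappa,1+\kappa]$. With $\varphi=\mathbf 1_{[0,1)}$ one gets a layered medium. With $\varphi$ smooth and $\kappa,\ve$ small, one gets a smooth, slowly varying medium as close to $a\equiv1$ as one wishes.

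For every $\om$, the Cauchy problem for (\ref{aKdV0}) is globally well posed in $H^1(\R)$; see Section \ref{S2}. From now on, \emph{solution} means a solution in $C(\R,H^1(\R))$.

\subsection*{Main results}
Our main theorem says that, in the long run, no mass at all is carried to the right at a positive speed.

\begin{thm}[Extinction of solitons]\label{T1}
Let $m=2,3$ or $4$, and assume {\rm(H1)} and {\rm(H2)}. For $\PP$-almost every $\om$ and all $\ve>0$, every solution of (\ref{aKdV0})-(\ref{alloy}) satisfies
\be\label{ext}
\lim_{t\to+\infty}\int_{x>\beta t}u^2(t,x)\,dx=0\quad\hbox{for all }\beta>0 .
\ee
Moreover, given $M,\beta,\delta>0$, there is $T=T(\om,\ve,M,\beta,\delta)$ such that all solutions with $\int u^2\le M$ satisfy
\be\label{unif}
\int_{x>y+\beta t}u^2(t,x)\,dx\le\int_{x>y}u^2(0,x)\,dx+\delta\qquad\hbox{for all }t\ge T,\ y\in\R.
\ee
\end{thm}

The proof rests on a rigidity result, for which we need a wide notion of purity.

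\begin{defn}\label{Dpure}
A solution $u$ is \emph{pure} if, for some $\beta>0$,
\be\label{pure}
\lim_{t\to+\infty}\int_{x<\beta t}u^2(t,x)\,dx=0\qquad\hbox{and}\qquad\lim_{t\to-\infty}\int_{x>\beta t}u^2(t,x)\,dx=0 .
\ee
\end{defn}

This is a two-sided version of the non dispersion condition of \cite{Fr}. No profile is prescribed. Solitons, multi-solitons and breathers with positive velocities are pure, and so is any solution that converges in $L^2$ to such objects as $t\to\pm\infty$. If (\ref{pure}) holds for some $\beta$, it holds for all smaller $\beta>0$.

\begin{thm}[Almost every medium is inelastic]\label{T2}
Let $m=2,3$ or $4$, and assume {\rm(H1)} only. For $\PP$-almost every $\om$ and all $\ve>0$, the only pure solution of (\ref{aKdV0})-(\ref{alloy}) is $u\equiv0$.
\end{thm}

\begin{rem}[Order of the quantifiers]
The exceptional set of media does not depend on the solution. Hence (\ref{ext}) holds even for initial data chosen with full knowledge of the medium. In (\ref{unif}), the time $T$ depends on the solution only through a bound on its mass. Some hypothesis such as (H1) is necessary, as the case $a\equiv1$ shows.
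\end{rem}

\begin{rem}[Asymptotically flat media]
Theorem \ref{T2} applies to independent $\om_n$, uniform on $[b_n-r_n,b_n+r_n]$, for any bounded sequences $b_n\in\R$ and $r_n>0$. Take $\sum_n\varphi(\cdot-n)\equiv1$, let $b_n$ have positive limits at $\pm\infty$, and let $r_n\to0$ as fast as desired. Then, almost surely, no soliton or multi-soliton emerges from the transition as a pure soliton or multi-soliton. This is an almost sure counterpart, for (\ref{aKdV0}), of the inelasticity in Theorem \ref{TMu}. It needs neither slow variation nor monotonicity, but it gives no bound on the defect.
\end{rem}

\begin{rem}[What is not proved]
We obtain no rate in (\ref{ext}). We do not exclude localized waves with nonpositive mean velocity, such as left-moving breathers when $m=3$. Our proofs also use that the coefficient depends on the evolution variable, as in the physical model. They do not cover a random coefficient $a(\ve x)$, for which the mass is not conserved.
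\end{rem}

\subsection*{Ideas of the proof}
We never compute the radiation. Instead, we show that a wave which does not radiate has only finitely many degrees of freedom, whereas the medium acts on it in infinitely many independent ways.

Fix the medium for $t\ge T$, and consider the states at time $T$ that never radiate afterwards. In the norm with weight $e^{-\ga(x-\si t)}$, the Airy flow is dissipative \emph{backward} in time; this is the mechanism of Kato \cite{Ka} and Pego-Weinstein \cite{PW}, reversed. The nonlinear term matters only near the points where the solution is large. By conservation of mass there are boundedly many such points, and we follow them through the quantiles of the mass distribution. A covering argument from the theory of attractors, the method of short trajectories \cite{MP}, then shows that these states form a set of finite dimension. The dimension is bounded in terms of the mass and the speed alone. This is important, because the energy is not conserved and we have no uniform $H^1$ bound. The same conclusion holds for the past.

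A pure solution therefore joins two finite dimensional sets, one determined by the medium in $t\le0$ and the other by the medium in $t\ge T$. We vary the medium in between. The solution is analytic in the $\om_n$, so the rank of this variation can be computed at $\om_n=0$, even if that value is far from the support of $\PP$. There the equation is linear, and stationary phase shows that the rank is infinite. A dimension count, in the spirit of Sauer-Yorke-Casdagli \cite{SYC} and Sontag \cite{So}, gives Theorem \ref{T2}.

Finally, if (\ref{unif}) fails, we find curves of positive speed near which a solution is not small for a positive fraction of the time. Averaging along these curves produces a stationary random solution. Stationarity forces it to belong to $H^1$ and to be pure, in contradiction with Theorem \ref{T2}. The reduction of an asymptotic statement to a Liouville theorem, and the use of almost monotone localized masses, come from Martel and Merle \cite{MM1,MM2}.

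\medskip

Section \ref{S2} collects estimates valid for all solutions, and Section \ref{S3} shows that pure solutions are smooth and exponentially localized. The dimension bound is proved in Section \ref{S4} and the rank property in Section \ref{S5}. Theorems \ref{T2} and \ref{T1} are proved in Sections \ref{S6} and \ref{S7}.

\medskip

\noindent{\bf Notation.} Replacing $u$ by $\ve^{-\frac2{3(m-1)}}u(\ve^{-1}t,\ve^{-1/3}x)$, we assume $\ve=1$, so that the equation is
\be\label{aKdV}
u_t+(u_{xx}+a(t)u^m)_x=0 .
\ee
Let $\mathcal A(A)$ be the class of locally piecewise $C^1$ functions $a$ such that $|a|\le A$ and the variation of $a$ on each unit interval is at most $A$. All $a_\om$, $\om\in\Omega$, belong to one such class. If $u$ solves (\ref{aKdV}), then $u(-t,-x)$ solves it with the coefficient $a(-t)\in\mathcal A(A)$. We call this \emph{reflection}.

We write $\|\cdot\|$ for the norm of $L^2(\R)$, and $\N=\{0,1,2,\dots\}$. The letter $K$ denotes positive constants that depend only on $m$, $A$, a bound $M$ for the mass, and a speed $\si>0$. Numbered constants keep their values.

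For a subset $E$ of a metric space, $\dim E\le D$ means that $E$ is a countable union of sets of upper box dimension at most $D$. Such bounds add under Cartesian products, and are multiplied by $1/\alpha$ under $\alpha$-H\"older maps. If $E\subset\R^r$ and $\dim E\le D<r$, then $E$ is Lebesgue null.

\section{Preliminaries}\label{S2}

\subsection{The Cauchy problem}

\begin{prop}\label{Cauchy}
Let $a\in\mathcal A(A)$, $s\in\R$, and $f\in H^1(\R)$ with $\|f\|^2\le M$. There is a solution $u(t)=S_a(t,s)f$ of (\ref{aKdV}) with $u(s)=f$ and $u_x\in L^4_{loc}(\R,L^\infty)$. It has the following properties.
\begin{enumerate}
\item The mass $\|u(t)\|^2$ is constant, and
\be\label{H1}
1+\|u_x(t)\|^2\le K(1+\|u_x(t')\|^2)\quad\hbox{if }|t-t'|\le1 .
\ee
\item If $f$ is in the Schwartz class $\mathcal S(\R)$, so is $u(t)$ for all $t$.
\item For fixed $s,t$, the function $S_{a_\om}(t,s)f\in H^1$ depends on finitely many $\om_n$. It is jointly real analytic in these $\om_n\in\R$ and in $f\in H^1$.
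\end{enumerate}
\end{prop}

\begin{proof}
We follow Kenig, Ponce and Vega. On an interval $I\ni s$ with $|I|\le1$, set
$$
|||u|||:=\|u\|_{L^\infty_IH^1}+\|u_{xx}\|_{L^\infty_xL^2_I}+\|u\|_{L^2_xL^\infty_I}+\|u_x\|_{L^4_IL^\infty_x}.
$$
The smoothing, maximal function and Strichartz estimates of \cite{KPV1,KPV2} give $|||e^{-(t-s)\partial_x^3}f|||\le K\|f\|_{H^1}$. H\"older's inequality gives
$\|(u_1\cdots u_m)_x\|_{L^1_IH^1}\le K|I|^{1/2}\prod_i|||u_i|||$.
Hence the Duhamel map is a contraction on a ball if $|I|$ is small in terms of $A$ and $\|f\|_{H^1}$. This map is a continuous polynomial in $(u,f,a)$, with $a\in L^\infty(I)$. By the implicit function theorem, its fixed point is analytic in $(f,a)$.

Higher regularity persists, by the usual estimate $|\frac d{dt}\|u\|_{H^k}^2|\le K_k\|u\|_{L^\infty}^{m-2}\|u_x\|_{L^\infty}\|u\|_{H^k}^2$. Decay persists as in \cite{Ka}. Indeed, for an $H^\infty$ solution the time derivative of $\int\langle x\rangle^k(\partial_x^ju)^2$ is bounded, locally in time, by a multiple of
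$\int\langle x\rangle^{k-1}(\partial_x^{j+1}u)^2+\sum_{i\le j}\int\langle x\rangle^k(\partial_x^iu)^2$.
One truncates the weights and argues by induction on $k$. These estimates use only that $a$ is bounded.

By approximation, the mass is conserved and $d(\frac12\|u_x\|^2-aP)=-P\,da$, where $P:=\frac1{m+1}\int u^{m+1}$. The Gagliardo-Nirenberg inequality gives $|P|\le K(1+\|u_x\|^2)^{3/4}$. Thus the supremum $h$ of $1+\|u_x\|^2$ between $t'$ and $t$ satisfies $h\le1+\|u_x(t')\|^2+Kh^{3/4}$. This proves (\ref{H1}) and global existence. Item (3) follows by composing finitely many local flows.
\end{proof}

\subsection{A dispersive estimate}
The first part of the next lemma contains the uniqueness of solutions. In the second part, what matters is that the power of $h$ is less than one.

\begin{lem}\label{Disp}
Let $a\in\mathcal A(A)$. Let $v\in L^2_{loc}(\R,H^1(\R))$ solve (\ref{aKdV}) in the sense of distributions, with $\|v(t)\|^2\le M$ for almost every $t$.
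\begin{enumerate}
\item $v$ coincides with one of the solutions of Proposition \ref{Cauchy}.
\item If $1+\|v_x(t)\|^2\le h$ on a unit interval $I_0$, then $\int_{I_0}(1+\|v(t)\|_{L^\infty})^6dt\le Kh^{3/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
By van der Corput's lemma \cite[Chapter VIII]{St}, the Airy kernel localized at frequencies $|\xi|\sim N$ is $O((N|t|)^{-1/2})$. Therefore
$$
\|e^{-t\partial_x^3}G_x\|_{L^\infty}\le K\sum_{N\in2^\Z}\frac{\min(N\|G\|_{L^1},\|G_x\|_{L^1})}{(N|t|)^{1/2}}\le K|t|^{-1/2}\|G\|_{L^1}^{1/2}\|G_x\|_{L^1}^{1/2}.
$$
We also have the Strichartz estimate $\|e^{-t\partial_x^3}f\|_{L^6_tL^\infty_x}\le K\|f\|$. It follows from the $O(|t|^{-1/3})$ bound on the Airy kernel by the $TT^*$ argument.

Since $v^m\in L^1_{loc}(\R,L^1)$, we may take $v$ weakly continuous in $L^2$, and Duhamel's formula holds. Let $U(t):=1+\|v(t)\|_{L^\infty}$. Then $U\in L^4_{loc}$, because $\|v\|_{L^\infty}^2\le\|v\|\,\|v_x\|$. Apply the above estimates with $G=v^m$, and recall that $m-2\le2$. On any interval $I$ with $|I|\le1$ we obtain
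\be\label{U}
U(t)\le U_0(t)+K\int_I|t-s|^{-1/2}\|v_x(s)\|^{1/2}U(s)^2\,ds,\qquad\|U_0\|_{L^6(I)}\le K .
\ee

(1) The function $k:=\|v_x\|^{1/2}U$ belongs to $L^2_{loc}$. Consider the positive operator $\Gamma g:=K\int_I|\cdot-s|^{-1/2}k(s)g(s)ds$. By the Hardy-Littlewood-Sobolev inequality, its norm on $L^4(I)$ and on $L^6(I)$ is at most $K\|k\|_{L^2(I)}$, which is less than $\frac12$ if $I$ is short. Iterating $U\le U_0+\Gamma U$ gives $U\le\sum_n\Gamma^nU_0$. Hence $U\in L^6_{loc}$, and so $(v^m)_x\in L^1_{loc}(\R,L^2)$.

Choose $s$ with $v(s)\in H^1$, and put $u(t):=S_a(t,s)v(s)$ and $w:=v-u$. Now $w$ solves the Airy equation with a source in $L^1_{loc}(\R,L^2)$, so the $L^2$ identity is valid:
$$
\frac d{dt}\|w\|^2=2a\int((u+w)^m-u^m)w_x=-2a\sum_{i=1}^{m-1}\binom mi\frac1{i+1}\int(u^{m-i})_xw^{i+1}.
$$
The right side is bounded in modulus by $K\|u_x\|_{L^\infty}(\|u\|_{L^\infty}+U)^{m-2}\|w\|^2$. The coefficient of $\|w\|^2$ is locally integrable, and so $w\equiv0$.

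(2) For $I\subset I_0$, (\ref{U}) and Young's inequality give $\|U\|_{L^6(I)}\le K+Kh^{1/4}|I|^{1/3}\|U\|^2_{L^6(I)}$. By continuity with respect to $I$, we get $\|U\|_{L^6(I)}\le2K$ whenever $|I|\le ch^{-3/4}$, with $c>0$ a small constant. Now sum over a partition of $I_0$.
\end{proof}

\subsection{Virial estimate and quantiles of the mass}
Given $\si>0$, define
$$
\ga:=\min\Big(\frac12,\sqrt{\frac\si8}\Big),\qquad\psi(x):=\frac1{1+e^{-2\ga x}},\qquad\theta:=\psi'=2\ga\psi(1-\psi).
$$
The function $\theta$ is even, decreases in $|x|$, is comparable to $e^{-2\ga|x|}$, and has integral one. Moreover,
\be\label{psi}
|\theta'|\le\theta,\qquad|\theta''|\le\frac\si2\theta,\qquad\psi\le e^{2\ga x},\qquad\theta\le1-\psi\le e^{-2\ga x}.
\ee
For a solution $u$, let
$$
\MM(t,y):=\int\psi(x-y)u^2(t,x)dx,\qquad\rho(t,y):=-\partial_y\MM(t,y)=\int\theta(x-y)u^2(t,x)dx .
$$

\begin{lem}\label{Virial}
There are $\mu_0,K_0>0$, depending only on $m,A,M,\si$, with the following property. Let $u$ be a solution of mass at most $M$. Let $\CC(t)$ be the union of the intervals $[k,k+1]$, $k\in\Z$, such that $\int_k^{k+1}u^2(t)\ge\mu_0$. Then
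\be\label{kato}
\partial_t\MM(t,y)\le-2\int\theta(x-y)u_x^2\,dx+\si\rho(t,y)+K_0\int_{\CC(t)}\theta(x-y)u^2dx .
\ee
\end{lem}

\begin{proof}
Kato's identity \cite{Ka} extends to $H^1$ solutions by approximation. It reads
$$
\partial_t\MM=\int\theta(x-y)\Big(-3u_x^2+\frac{2m}{m+1}a(t)u^{m+1}\Big)+\int\theta''(x-y)u^2 .
$$
The last term is at most $\frac\si2\rho$. On a unit interval $I$, with $\mu:=\int_Iu^2$, we have
\be\label{sob}
\|u\|_{L^\infty(I)}^2\le\mu+2\mu^{1/2}\|u_x\|_{L^2(I)} .
\ee
Since $m<5$, Young's inequality gives, for each $\alpha>0$,
$$
\int_I|u|^{m+1}\le\alpha\int_Iu_x^2+K_\alpha\Big(\mu^{\frac{m-1}2}+\mu^{\frac{2(m-1)}{5-m}}\Big)\int_Iu^2 .
$$
The weight $\theta(\cdot-y)$ varies on $I$ by a factor at most $e$. Choose $\alpha$ small, then $\mu_0$ small, and sum over $I=[k,k+1]$. On the intervals of $\CC(t)$ we simply use $\mu\le M$.
\end{proof}

Put $c_0:=2\si+K_0$. From (\ref{kato}),
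\be\label{kato2}
\partial_t\MM(t,y)\le-2\int\theta(x-y)u_x^2\,dx+c_0\rho(t,y).
\ee
Integration in time gives the local smoothing bound
\be\label{smooth}
\sup_{t,y\in\R}\int_t^{t+1}\!\!\int_y^{y+1}u_x^2\le K_1 .
\ee
For $0<\delta<\|u\|^2$, define the \emph{quantile} $Y_\delta(t)$ by $\MM(t,Y_\delta(t))=\delta$. Since $\rho>0$, it is well defined, continuous and piecewise $C^1$. By (\ref{kato2}),
\be\label{speed}
Y_\delta'(t)=\frac{\partial_t\MM}{\rho}(t,Y_\delta(t))\le c_0 .
\ee

\section{Decay of pure solutions}\label{S3}

The following lemma adapts the decay and smoothness results for non dispersive solutions in \cite{MM1,LM,Fr}.

\begin{lem}\label{Decay}
Let $a\in\mathcal A(A)$, and let $u$ be a solution satisfying (\ref{pure}) with $\beta=2\si$. Then, for every $T\in\R$,
\be\label{decay}
\sup_{t\ge T}\|e^{-\ga(x-\si t)}u(t)\|<\infty,\qquad\sup_{t\le T}\|e^{\ga(x-\si t)}u(t)\|<\infty .
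\ee
Moreover, $u(t)\in\mathcal S(\R)$ for all $t$.
\end{lem}

\begin{proof}
{\bf Step 1. Exponential decay.} For $y\in\R$, let $\mathcal I(t):=\int(1-\psi)(x-y-\si t)u^2(t,x)dx$. By (\ref{kato}) and conservation of mass,
\be\label{Ip}
\mathcal I'(t)\ge-K_0\int_{\CC(t)}\theta(x-y-\si t)u^2dx .
\ee
By (\ref{pure}), $\mathcal I(t)\to0$ as $t\to+\infty$. Also, there is $t_0\ge0$, independent of $y$, such that $\CC(t)\subset\{x\ge2\si t-1\}$ for $t\ge t_0$. For such $t$, (\ref{psi}) gives $\mathcal I'(t)\ge-Ke^{2\ga y}e^{-2\ga\si t}$, whence $\mathcal I(t)\le Ke^{2\ga y}$.

For all $t$, (\ref{psi}) and (\ref{Ip}) give $\mathcal I'\ge-K_0\mathcal I$. Thus $\mathcal I(t)\le Ke^{K_0(t_0-t)}e^{2\ga y}$ for $t\le t_0$. As $y\to-\infty$, the function $e^{-2\ga y}(1-\psi)(x-y)$ increases to $e^{-2\ga x}$. This proves the first bound in (\ref{decay}). The second follows by reflection.

\smallskip\noindent
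{\bf Step 2. Smoothness.} The functions $W_\pm:=e^{\pm\ga x}u$ are bounded in $L^2$, locally in time, and
$$
\partial_tW_\pm+(\partial_x\mp\ga)^3W_\pm=-a(\partial_x\mp\ga)(u^{m-1}W_\pm).
$$
The real part of $(i\xi\mp\ga)^3$ is $\pm(3\ga\xi^2-\ga^3)$. Hence, for $0<\pm t\le1$, the linear flow maps $H^{s-1}$ to $H^{s+1/2}$ with norm $O(|t|^{-3/4})$.

Suppose that $W_\pm$ are locally bounded in $H^s$, $s\ge0$. Then $u=(W_++W_-)/(2\cosh\ga x)$ is locally bounded in $H^{\max(s,1)}$, so the right sides are locally bounded in $H^{s-1}$. Duhamel's formula, used forward for $W_+$ and backward for $W_-$, bounds $W_\pm$ in $H^{s+1/2}$. By induction, $W_\pm(t)\in H^s$ for all $s$.
\end{proof}

\section{Backward contraction and finite dimension}\label{S4}

Fix $A,M,\si$. For $a\in\mathcal A(A)$ and an integer $L\ge1$, let $\KK_L^+(a)$ be the set of $f\in H^1(\R)$ such that
\be\label{KL}
\|f\|^2\le M,\qquad\|e^{\ga|x|}f\|\le L,\qquad\sup_{t\ge0}\|e^{-\ga(x-\si t)}S_a(t,0)f\|\le L .
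\ee
Put $\KK^+(a):=\bigcup_L\KK^+_L(a)$. These sets depend only on the restriction of $a$ to $t>0$.

\begin{prop}\label{Dim}
There is $D=D(m,A,M,\si)<\infty$ such that, for all $a\in\mathcal A(A)$ and all $L$, the set $\KK_L^+(a)$ has upper box dimension at most $D$ for the norm $\|e^{-\ga x}\cdot\|$.
\end{prop}

\begin{proof}
We identify $f$ with the solution $u(t)=S_a(t,0)f$. Throughout, $n$ is an integer that is large in terms of $L$. No constant $K$ depends on $L$ or $n$.

\smallskip\noindent
{\bf Step 1. The $H^1$ norm is bounded on average.} By (\ref{psi}) and (\ref{KL}),
\be\label{tails}
\MM(0,y)\le L^2e^{-2\ga y},\qquad\|u\|^2-\MM(t,y)\le L^2e^{2\ga y}\quad(t\ge0).
\ee
Hence $\MM(0,y)-\MM(n,y)\le L^2e^{-2\ga|y|}$. Integrating (\ref{kato2}) over $(t,y)\in[0,n]\times\R$, we get
$2\int_0^n\|u_x\|^2dt\le L^2/\ga+c_0Mn$.
Let $h_j$ be the least integer such that $1+\|u_x\|^2\le h_j$ on $[j,j+1]$. By (\ref{H1}), for large $n$,
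\be\label{sumh}
\sum_{j=0}^{n-1}h_j\le K_2n .
\ee

\smallskip\noindent
{\bf Step 2. The difference of two solutions.} Let $u_1,u_2\in\KK_L^+(a)$. Set
$$
W:=e^{-\ga(x-\si t)}(u_1-u_2),\qquad V:=\sum_{i=0}^{m-1}u_1^iu_2^{m-1-i}.
$$
We call $\|W(t)\|$ the \emph{distance at time $t$} between $u_1$ and $u_2$. It is at most $2L$ for all $t\ge0$. We have
\be\label{eqW}
W_t+(\partial_x+\ga)^3W-\ga\si W=-a(\partial_x+\ga)(VW).
\ee
The left side has constant coefficients and is parabolic backward in time. The right side is locally bounded in $H^{-1}$. Taking the Fourier transform in $x$, one sees that $W$ is continuous in $L^2$, locally square integrable in $H^1$, and that
$$
\frac12\frac d{dt}\|W\|^2=3\ga\|W_x\|^2+\ga(\si-\ga^2)\|W\|^2+a\int VW(W_x-\ga W).
$$
With $b:=\ga\si/4$, Young's inequality yields
\be\label{enW}
\frac d{dt}\|W\|^2\ge4\ga\|W_x\|^2+4b\|W\|^2-K_3\int V^2W^2 .
\ee
Note that $V^2\le K(1+|u_1|^6+|u_2|^6)$. If $u_1$ and $u_2$ have the same $h_j$, then Lemma \ref{Disp}(2) and Gronwall's inequality give
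\be\label{lip}
\|W(j)\|\le\exp(K_4h_j^{3/4})\,\|W(j+1)\| .
\ee

We now fix some constants, all independent of $L$ and $n$. Choose $\kappa\in(0,\frac18)$, $H$ and $\eta>0$ such that
\be\label{const}
K_4K_2^{3/4}(2\kappa)^{1/4}\le\frac b4,\qquad H=\frac{K_2}\kappa,\qquad K_3(m\eta^{m-1})^2\le b .
\ee
By (\ref{sob}), there is $\delta\in(0,1)$ such that
\be\label{conc}
\|u_x(t)\|^2\le H\ \hbox{ and }\ |u(t,x)|>\eta\quad\Longrightarrow\quad\rho(t,y)\ge2\delta\ \hbox{ for }|y-x|\le\tfrac12 .
\ee

\smallskip\noindent
{\bf Step 3. Itineraries.} Consider the integers $i\ge1$ such that $(i+1)\delta\le\|u\|^2$. There are at most $M/\delta$ of them, and possibly none. For these $i$, put $y_i(j):=\lfloor Y_{i\delta}(j)\rfloor$.

Let $\ell:=(2\ga)^{-1}\log(L^2/\delta)$. By (\ref{tails}), $|Y_{i\delta}(0)|\le\ell$ and $Y_{i\delta}(n)\ge-\ell$. Together with (\ref{speed}), this shows that the total variation of $Y_{i\delta}$ on $[0,n]$ is at most $2c_0n+2\ell$. Thus, for large $n$,
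\be\label{sumy}
|y_i(0)|+\sum_{j=0}^{n-1}|y_i(j+1)-y_i(j)|\le(2c_0+2)n .
\ee
The \emph{itinerary} of $u$ consists of the number of indices $i$, the sequences $(y_i(j))_{0\le j\le n}$, and the sequence $(h_j)_{0\le j<n}$. The number of points of $\Z^{n+1}$ with $\ell^1$ norm at most $N$ is bounded by $2^{n+1}\binom{N+n+1}{n+1}$. By (\ref{sumh}) and (\ref{sumy}), there are therefore at most $e^{K_5n}$ itineraries.

Fix one itinerary, and let $R:=(2c_0+2)M/(\delta\kappa)$. Call $j\in\{0,\dots,n-1\}$ \emph{good} if
$$
h_j\le H\qquad\hbox{and}\qquad\sum_i|y_i(j+1)-y_i(j)|\le R,
$$
and \emph{bad} otherwise. At most $2\kappa n$ indices are bad. H\"older's inequality, (\ref{sumh}) and (\ref{const}) give
\be\label{bad}
K_4\sum_{j\ \mathrm{bad}}h_j^{3/4}\le\frac{bn}4 .
\ee
For good $j$, let $\Lambda_j:=\bigcup_i\{x:|x-y_i(j)|\le R+c_0+2\}$. We claim that every solution with the given itinerary satisfies
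\be\label{small}
|u(t,x)|\le\eta\qquad\hbox{for }t\in[j,j+1],\ x\notin\Lambda_j .
\ee
Indeed, suppose $|u(t,x)|>\eta$. By (\ref{conc}), the values of $\MM(t,\cdot)$ on $[x-\frac12,x+\frac12]$ fill a subinterval of $(0,\|u\|^2)$ of length at least $2\delta$. So $|Y_{i\delta}(t)-x|\le\frac12$ for one of our indices $i$. By (\ref{speed}), $Y_{i\delta}(j+1)-c_0\le Y_{i\delta}(t)\le Y_{i\delta}(j)+c_0$. Hence $x\in\Lambda_j$.

\smallskip\noindent
{\bf Step 4. Contraction on good intervals.} We claim that there is $N_0=N_0(m,A,M,\si)$ with the following property. Let $j$ be good, and let $\mathcal F$ be a family of solutions with the given itinerary, of diameter at most $d$ at time $j+1$. Then $\mathcal F$ is a union of at most $N_0$ subfamilies, each of diameter at most $e^{-b}d$ at time $j$.

Take two members of $\mathcal F$. On $[j,j+1]$ we have $|V|\le K$, since $h_j\le H$. By (\ref{small}) and (\ref{const}), we also have $K_3V^2\le b$ outside $\Lambda_j$. Therefore (\ref{enW}) gives
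\be\label{squeeze}
\|W(j)\|^2\le e^{-3b}d^2+K_6\int_j^{j+1}\!\!\int_{\Lambda_j}W^2 .
\ee
From (\ref{enW}), Gronwall's inequality and (\ref{eqW}), we also get
\be\label{cpt}
\int_j^{j+1}\big(\|W\|_{H^1}^2+\|W_t\|_{H^{-2}}^2\big)dt\le Kd^2 .
\ee
The set $[j,j+1]\times\Lambda_j$ is a union of at most $M/\delta$ translates of one fixed rectangle. By the Aubin-Lions lemma \cite{Si}, the functions $W/d$ that satisfy (\ref{cpt}) form a totally bounded set in $L^2$ of each of these rectangles. The covering numbers do not depend on the position of the rectangle.

Fix $u_2\in\mathcal F$ and let $u_1$ vary. It follows that $\mathcal F$ splits into at most $N_0$ subfamilies, within each of which the last term of (\ref{squeeze}) is at most $(e^{-2b}-e^{-3b})d^2$. This proves the claim.

\smallskip\noindent
{\bf Step 5. Conclusion.} The solutions with a given itinerary have diameter at most $2L$ at time $n$. Go backward from $j=n-1$ to $j=0$, using Step 4 when $j$ is good and (\ref{lip}) when $j$ is bad. By (\ref{bad}), we obtain at most $N_0^n$ families whose diameters at time $0$ are at most
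$$
2L\exp\Big(-b(1-2\kappa)n+\frac{bn}4\Big)\le2Le^{-bn/2}.
$$
So, for all large $n$, the set $\KK_L^+(a)$ is covered by $(e^{K_5}N_0)^n$ sets of this diameter. The proposition follows with $D:=2(K_5+\log N_0)/b$.
\end{proof}

By reflection, define $\KK_L^-(a):=\{f(-\cdot):f\in\KK_L^+(a(-\cdot)),\ \|f\|_{H^2}\le L\}$ and $\KK^-(a):=\bigcup_L\KK_L^-(a)$. These sets depend only on the restriction of $a$ to $t<0$. The difference $w$ of two elements of $\KK^-_L(a)$ satisfies
$$
\|w\|_{H^1}^4\le\|w\|_{H^2}^2\|w\|^2\le\|w\|_{H^2}^2\|e^{-\ga x}w\|\,\|e^{\ga x}w\|\le(2L)^3\|e^{\ga x}w\| .
$$
Consequently,
\be\label{dimminus}
\dim\KK^-(a)\le4D\quad\hbox{for the $H^1$ norm.}
\ee

\section{Variations of the medium}\label{S5}

In this section $\om$ is any bounded real sequence, not necessarily in $\Omega$. Let $J\subset\N$ be finite and nonempty, and let $T\ge\max J+q$ be an integer. We call such a pair $(J,T)$ \emph{admissible}. Define
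$$
z_j(T):=\partial_{\om_j}S_{a_\om}(T,0)f,\qquad G_{J,T}(\om,f):=\det\Big(\int z_j(T)z_{j'}(T)\,dx\Big)_{j,j'\in J}.
$$
By Proposition \ref{Cauchy}, $G_{J,T}$ is a real analytic function of $f\in H^1$ and of the $\om_n$ with $-q<n<T$. It is nonzero exactly when the $z_j(T)$, $j\in J$, are linearly independent.

\begin{prop}\label{Rank}
Let $f\in\mathcal S(\R)\setminus\{0\}$, $p\in\N$ and $r\ge1$, and fix the $\om_n$ with $n<p$. There is an admissible pair $(J,T)$, with $|J|=r$ and $T>p$, such that $G_{J,T}(\om,f)$ does not vanish identically as a function of $(\om_p,\dots,\om_{T-1})\in\R^{T-p}$.
\end{prop}

\begin{proof}
{\bf Step 1. Reduction to the Airy flow.} Take $\om_n=0$ for all $n\ge p$. Then $a_\om(t)=0$ for $t\ge p+q$. For these times the solution is $e^{-t\partial_x^3}g$, where $g\in\mathcal S(\R)\setminus\{0\}$ by Proposition \ref{Cauchy}. For $j\ge p+q$ and $T\ge j+q$, differentiation of Duhamel's formula gives
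$$
z_j(T)=-e^{-T\partial_x^3}Z_j,\qquad Z_j:=\int\varphi(t-j)\,e^{t\partial_x^3}\partial_x\big[(e^{-t\partial_x^3}g)^m\big]dt .
$$
It suffices to show that the $Z_j$, $j\ge p+q$, span a space of dimension at least $r$.

\smallskip\noindent
{\bf Step 2. Stationary phase.} Let $\check\varphi(s):=\int\varphi(t)e^{its}dt$. This is a nonzero entire function, and all its derivatives are bounded on $\R$. Fix $k\ne0$. Up to a nonzero constant factor,
$$
\widehat Z_j(k)=k\int_{\xi_1+\dots+\xi_m=k}e^{ij\Phi}\,\check\varphi(\Phi)\prod_{\nu=1}^m\hat g(\xi_\nu)\,d\xi,\qquad\Phi:=\sum_{\nu=1}^m\xi_\nu^3-k^3 .
$$
The amplitude is a Schwartz function on the hyperplane of integration.

A point is critical for $\Phi$ if and only if all the $\xi_\nu^2$ are equal. Thus the critical points are given by $\xi_\nu=\pm k/l$, with $(m+l)/2$ plus signs, where $l\in\{m,m-2\}$ and $l\ge1$. The critical values are
$$
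\Phi_l(k):=(l^{-2}-1)k^3 .
$$
For $l=m$ there is exactly one critical point. The Hessian is the form $6\sum\xi_\nu\zeta_\nu^2$ restricted to $\sum\zeta_\nu=0$. It is degenerate only if $\sum1/\xi_\nu=0$, and here $\sum1/\xi_\nu=l^2/k\ne0$.

Furthermore, $|\nabla\Phi|$ is bounded below outside a compact set. Otherwise there would be a sequence with $|\xi|\to\infty$ along which all $\xi_\nu^2-\xi_1^2$ stay bounded. Along a subsequence we would have $k=l'\xi_1+o(1)$ for a fixed integer $l'$, which is impossible since $k\ne0$.

The method of stationary phase \cite[Chapter VIII]{St}, with integration by parts away from the critical points, now gives
\be\label{sp}
j^{\frac{m-1}2}\widehat Z_j(k)=\sum_l\alpha_l(k)e^{ij\Phi_l(k)}+o(1)\quad\hbox{as }j\to\infty .
\ee
Here $\alpha_m(k)=c(k)\check\varphi(\Phi_m(k))\hat g(k/m)^m$ with $c(k)\ne0$. In particular, $\alpha_m\ne0$ on a nonempty open set.

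\smallskip\noindent
{\bf Step 3. Independence.} Choose $k_1,\dots,k_r$ in this open set such that $\Phi_m(k_\nu)-\Phi_l(k_{\nu'})\notin2\pi\Z$ whenever $(l,\nu')\ne(m,\nu)$. Almost every choice has this property. Suppose the $Z_j$ span a space of dimension less than $r$. Then there is $(d_1,\dots,d_r)\in\mathbb C^r\setminus\{0\}$ with $\sum_{\nu'}d_{\nu'}\widehat Z_j(k_{\nu'})=0$ for all $j\ge p+q$. Multiply by $j^{(m-1)/2}e^{-ij\Phi_m(k_\nu)}$ and take Ces\`aro means in $j$. By (\ref{sp}), $d_\nu\alpha_m(k_\nu)=0$ for each $\nu$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S6}

Fix rational numbers $M,\si>0$. Let $\Sigma$ be the Borel set of pairs $(\om,f)\in\Omega\times H^1$ such that $0<\|f\|^2\le M$ and $S_{a_\om}(t,0)f$ satisfies (\ref{pure}) with $\beta=2\si$. It is enough to prove that the projection of $\Sigma$ on $\Omega$ is $\PP$-null. By Lemma \ref{Decay}, every $(\om,f)\in\Sigma$ satisfies
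\be\label{ends}
f\in\mathcal S(\R)\cap\KK^-(a_\om),\qquad S_{a_\om}(T,0)f\in\KK^+(a_\om(T+\cdot))\quad\hbox{for all }T\in\N .
\ee
The set $\KK^-(a_\om)$ depends only on the $\om_n$ with $n<0$. The set $\KK^+(a_\om(T+\cdot))$ depends only on those with $n>T-q$. Let $D$ be given by Proposition \ref{Dim}, and fix an integer $r>5D$. For $J\subset\Z$, write $\om_J:=(\om_n)_{n\in J}$.

\smallskip\noindent
{\bf Step 1. A criterion.}

\begin{lem}\label{Null}
Let $J\subset\N$ with $|J|=r$. Let $F$ be an $\R^r$-valued $C^1$ function of $f\in H^1$ and of finitely many $\om_n\in\R$. For each $\om\in\Omega$, let $\mathcal E(\om)\subset\R^r$ be a set that does not depend on $\om_J$, with $\dim\mathcal E(\om)\le D$. Suppose that, on a Borel set $\Sigma'\subset\Sigma$,
$$
\det\partial_{\om_J}F(\om,f)\ne0\qquad\hbox{and}\qquad F(\om,f)\in\mathcal E(\om).
$$
Then the projection of $\Sigma'$ on $\Omega$ is $\PP$-null.
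\end{lem}

\begin{proof}
The projection is a Souslin set, hence universally measurable \cite[Theorem 21.10]{Ke}. By (H1), it suffices to fix the $\om_n$ with $n\notin J$, and to show that the resulting section in $\R^r$ is Lebesgue null. This choice fixes both $\mathcal E:=\mathcal E(\om)$ and $\KK^-:=\KK^-(a_\om)$.

Near each point where the determinant is nonzero, the map $(\om_J,f)\mapsto(F(\om,f),f)$ has a Lipschitz inverse. Since $\R^r\times H^1$ is separable, countably many such neighborhoods suffice. By (\ref{ends}), the section is thus contained in countably many Lipschitz images of subsets of $\mathcal E\times\KK^-$. By (\ref{dimminus}), its dimension is at most $5D<r$.
\end{proof}

We now cover $\Sigma$ by countably many sets to which the lemma applies.

\smallskip\noindent
{\bf Step 2. Points of large rank.} Let $(\om,f)\in\Sigma$, and suppose that $G_{J,T}(\om,f)\ne0$ for some admissible pair with $|J|=r$. Fix once and for all a countable subset of $C_c^\infty(\R)$ that is dense in $L^2$. We can choose $g_1,\dots,g_r$ in this subset such that
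$$
F(\om,f):=\Big(\int g_i\,S_{a_\om}(T,0)f\,dx\Big)_{1\le i\le r}
$$
satisfies $\det\partial_{\om_J}F\ne0$ at the given point.

Let $\mathcal E(\om)$ be the image of $\KK^+(a_\om(T+\cdot))$ under $w\mapsto(\int g_iw)_i$. This map is Lipschitz for the norm $\|e^{-\ga x}\cdot\|$, so $\dim\mathcal E(\om)\le D$. Since $\max J\le T-q$, the set $\mathcal E(\om)$ does not depend on $\om_J$. By (\ref{ends}), Lemma \ref{Null} applies to $\Sigma\cap\{\det\partial_{\om_J}F\ne0\}$. There are countably many choices of $J$, $T$ and $g_1,\dots,g_r$.

\smallskip\noindent
{\bf Step 3. The remaining points.} Let now $(\om,f)\in\Sigma$ be such that $G_{J,T}(\om,f)=0$ for all admissible pairs with $|J|=r$. Put $T_0:=0$. For $i=1,\dots,r$ in turn, apply Proposition \ref{Rank} with $p=T_{i-1}$ and with the given values of $\om_n$, $n<p$. We obtain an admissible pair $(J_i,T_i)$ with $T_i>T_{i-1}$.

View $G_{J_i,T_i}$ as a function of the block of variables $(\om_n)_{T_{i-1}\le n<T_i}$, with $f$ and the other variables frozen. It is real analytic on the whole Euclidean space and is not identically zero. It vanishes at the given point, and therefore does so to a finite order. Hence there are a partial derivative $F_i$ of $G_{J_i,T_i}$ with respect to this block, possibly of order zero, and an index $n_i\in[T_{i-1},T_i)$, such that
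$$
F_i(\om,f)=0,\qquad\partial_{\om_{n_i}}F_i(\om,f)\ne0 .
$$
The function $F_i$ does not depend on $\om_{n_{i'}}$ for $i'>i$. Thus, with $F:=(F_1,\dots,F_r)$ and $J:=\{n_1,\dots,n_r\}$, the matrix $\partial_{\om_J}F$ is triangular, and it is invertible at the given point. Lemma \ref{Null}, with $\mathcal E=\{0\}$, applies to $\Sigma\cap\{F=0,\ \det\partial_{\om_J}F\ne0\}$. Again there are only countably many possible pairs $(F,J)$.

The sets of Steps 2 and 3 cover $\Sigma$, and Theorem \ref{T2} follows. \qed

\section{Proof of Theorem \ref{T1}}\label{S7}

Estimate (\ref{unif}) implies (\ref{ext}): apply it with $\beta/2$ in place of $\beta$, and with $y$ large and fixed. So we prove (\ref{unif}).

By Theorem \ref{T2}, there is a Borel set $\Omega_*\subset\Omega$ with $\PP(\Omega_*)=0$ that contains every $\om$ admitting a nonzero pure solution. By (H2) and Birkhoff's theorem, almost every $\bar\om\in\Omega$ satisfies
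\be\label{generic}
\frac1N\sum_{n=0}^{N-1}\boldsymbol\delta_{\tau^n\bar\om}\rightharpoonup\PP\quad\hbox{as }N\to\infty,
\ee
where $\boldsymbol\delta$ denotes a Dirac mass. Fix such an $\bar\om$, and suppose that (\ref{unif}) fails for it. After translations in $x$, there are $M,\beta,\delta_0>0$, times $T_k\to\infty$, and solutions $u_k$ of mass at most $M$, such that
\be\label{contra}
\int_{x>\beta T_k}u_k^2(T_k)>e_k+3\delta_0,\qquad e_k:=\int_{x>0}u_k^2(0).
\ee
We use the notation of Section \ref{S2} with $\si:=\beta/4$.

\smallskip\noindent
{\bf Step 1. A curve that carries mass.} We claim that there is $c_1>0$ with the following property. For all large $k$, there is a Lipschitz function $X_k:\R\to\R$ such that
\be\label{curve}
2\si\le X_k'\le c_0,\qquad\int_0^{T_k}\rho_k(t,X_k(t))\,dt\ge c_1T_k .
\ee
In this step we omit the index $k$ from $u$, $\MM$, $\rho$ and $Y_\delta$.

Choose $R$ with $M\psi(-R)\le\delta_0$. By (\ref{contra}), $\MM(0,R)\le e_k+\delta_0$ and $\MM(T_k,\beta T_k-R)>e_k+2\delta_0$. Hence, for every $\delta\in\Delta:=[e_k+\delta_0,e_k+2\delta_0]$,
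$$
Y_\delta(T_k)-Y_\delta(0)\ge4\si T_k-2R .
$$
For $0\le t\le T_k$, define
$$
X^\delta(t):=2\si t+\max_{0\le s\le t}\big(Y_\delta(s)-2\si s\big).
$$
By (\ref{speed}), $2\si\le(X^\delta)'\le c_0$. Also $X^\delta(T_k)-X^\delta(0)\ge3\si T_k$ for large $k$. Therefore $(X^\delta)'>2\si$ on a set of measure at least $\si T_k/c_0$. At almost every point of this set the running maximum is attained at $s=t$, and the derivatives of $X^\delta$ and $Y_\delta$ agree. So there
\be\label{push}
X^\delta(t)=Y_\delta(t)\qquad\hbox{and}\qquad Y_\delta'(t)>2\si .
\ee

It remains to choose $\delta$ so that $\rho$ is rarely small at these times. For $\eta>0$, let
$$
E:=\{(t,\delta)\in[0,T_k]\times\Delta:\ Y_\delta'(t)>2\si,\ \rho(t,Y_\delta(t))<\eta\}.
$$
If $(t,\delta)\in E$ and $y=Y_\delta(t)$, then (\ref{kato}) and (\ref{speed}) give $\si\rho(t,y)\le K_0\int_{\CC(t)}\theta(x-y)u^2dx$. For fixed $t$, change variables from $\delta$ to $y$, so that $|d\delta|=\rho\,dy$. We find
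$$
|\{\delta:(t,\delta)\in E\}|\le\frac{K_0}\si\int_{\CC(t)}u^2(t,x)\int_{\{y:\ \rho(t,y)<\eta\}}\theta(x-y)\,dy\,dx .
$$
For $x\in\CC(t)$ we have $\rho(t,y)\ge e^{-1}\mu_0\theta(x-y)$. The inner integral is thus at most $\int_{\{\theta<e\eta/\mu_0\}}\theta\le K\eta$. Consequently $|E|\le K\eta T_k$.

Fix $\eta$ such that $K\eta/\delta_0\le\si/(2c_0)$. By Fubini's theorem, there is $\delta\in\Delta$ with $|\{t:(t,\delta)\in E\}|\le\si T_k/(2c_0)$. For this $\delta$, (\ref{push}) shows that $\rho(t,X^\delta(t))\ge\eta$ on a set of measure at least $\si T_k/(2c_0)$. Extend $X^\delta$ to $\R$ with slope $2\si$, and call it $X_k$. This proves (\ref{curve}).

\smallskip\noindent
{\bf Step 2. A stationary limit.} Let $\mathcal Z$ be the set of triples $z=(\om,X,v)$ such that:
\begin{itemize}
\item $\om\in\Omega$, and $X:\R\to\R$ is Lipschitz with $X(0)=0$ and $2\si\le X'\le c_0$;
\item $v$ is a distributional solution of (\ref{aKdV}) on $\R^2$ with $a=a_\om$, which satisfies (\ref{smooth}) and $\|v(t)\|^2\le M$ for almost every $t$.
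\end{itemize}
We use the product topology for $\om$, locally uniform convergence for $X$, and the $L^2_{loc}(\R^2)$ topology for $v$.

The space $\mathcal Z$ is metrizable and compact. Indeed, by (\ref{sob}) and (\ref{smooth}), the functions $v$ are bounded in $L^6_{loc}(\R^2)$. The equation then bounds $v_t$ locally in $L^1_tH^{-3}_x$, and the Aubin-Lions-Simon lemma \cite{Si} gives compactness in $L^2_{loc}$. Since $m<6$, one can pass to the limit in $v^m$. The two bounds pass to the limit by lower semicontinuity.

The shift extends to a homeomorphism of $\mathcal Z$:
$$
\tau(\om,X,v):=\big(\tau\om,\ X(\cdot+1)-X(1),\ v(\cdot+1,\cdot+X(1))\big).
$$
Let $N_k:=\lceil T_k\rceil$, and set
$$
z_k:=\big(\bar\om,\ X_k-X_k(0),\ u_k(\cdot,\cdot+X_k(0))\big)\in\mathcal Z,\qquad\nu_k:=\frac1{N_k}\sum_{n=0}^{N_k-1}\boldsymbol\delta_{\tau^nz_k}.
$$
Along a subsequence, $\nu_k$ converges weakly to a $\tau$-invariant probability measure $\nu$. By (\ref{generic}), \emph{the law of $\om$ under $\nu$ is $\PP$}.

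\smallskip\noindent
{\bf Step 3. The limit has finite energy and is not trivial.} For $y\in\R$, define
$$
\mathcal P_y(z):=\int_0^1\!\!\int\theta(x-X(t)-y)v^2\,dx\,dt,\qquad\mathcal D_y(z):=\int_0^1\!\!\int\theta(x-X(t)-y)v_x^2\,dx\,dt .
$$
On $\mathcal Z$, the function $\mathcal P_y$ is continuous and $\mathcal D_y$ is lower semicontinuous. By (\ref{curve}),
\be\label{nonzero}
\int\mathcal P_0\,d\nu\ge c_1>0 .
\ee
Since $X_k'\ge0$, (\ref{kato2}) gives
$$
\frac d{dt}\MM_k(t,X_k(t)+y)\le-2\int\theta(x-X_k(t)-y)(\partial_xu_k)^2dx+c_0\rho_k(t,X_k(t)+y).
$$
Integrating over $[0,N_k]$, we get $2\int\mathcal D_y\,d\nu_k\le M/N_k+c_0\int\mathcal P_y\,d\nu_k$. First let $k\to\infty$, and then integrate in $y$. The result is
$$
2\int_{\mathcal Z}\int_0^1\|v_x(t)\|^2dt\,d\nu\le c_0M .
$$
By invariance, $v\in L^2_{loc}(\R,H^1)$ for $\nu$-almost every $z$. Let $\mathcal Z_0$ be the invariant Borel set on which $v\in L^2_{loc}(\R,H^1)$ and $v\ne0$. By (\ref{nonzero}), $\nu(\mathcal Z_0)>0$. By Lemma \ref{Disp}(1), on $\mathcal Z_0$ the function $v$ is a solution in $C(\R,H^1)$, with constant positive mass.

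\smallskip\noindent
{\bf Step 4. The limit is pure.} Fix a rational $s\in(0,1)$. For $z\in\mathcal Z_0$, let $Y(t)$ be the quantile of $v$ at the level $s\|v\|^2$, and put $g(z):=Y(0)$. This is a finite function on $\mathcal Z_0$. It is Borel, because $v(0)$ is the $L^2$ limit of time averages of $v$. By the definition of $\tau$ and (\ref{speed}),
$$
g(\tau^nz)=Y(n)-X(n)\quad(n\in\Z),\qquad g\circ\tau-g\le c_0 .
$$
Birkhoff's theorem applies to functions that are bounded above. Apply it to $g\circ\tau-g$, for both $\tau$ and $\tau^{-1}$. It shows that $g(\tau^nz)/n$ has limits in $[-\infty,c_0]$ as $n\to\pm\infty$, almost everywhere on $\mathcal Z_0$. On the other hand, $g\circ\tau^n$ has the same law as $g$, so $g\circ\tau^n/n\to0$ in measure. Both limits are therefore zero, that is, $Y(n)=X(n)+o(|n|)$.

For real $t$, (\ref{speed}) gives $Y(\lceil t\rceil)-c_0\le Y(t)\le Y(\lfloor t\rfloor)+c_0$. Since $X'\ge2\si$, it follows that $Y(t)\ge\si t$ for large positive $t$, and $Y(t)\le\si t$ for large negative $t$. Recall that $\psi(0)=\frac12$. Hence
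\begin{align*}
\int_{x<\si t}v^2(t)&\le2\int(1-\psi)(x-Y(t))v^2(t)=2(1-s)\|v\|^2&&\hbox{for $t$ large and positive},\\
\int_{x>\si t}v^2(t)&\le2\int\psi(x-Y(t))v^2(t)=2s\|v\|^2&&\hbox{for $t$ large and negative}.
\end{align*}
Let $s\to1$ in the first inequality and $s\to0$ in the second. We conclude that, for almost every $z\in\mathcal Z_0$, the function $v$ is a nonzero pure solution in the medium $a_\om$. Therefore
$$
0<\nu(\mathcal Z_0)\le\nu(\{z:\om\in\Omega_*\})=\PP(\Omega_*)=0 .
$$
This contradiction proves (\ref{unif}), and Theorem \ref{T1}. \qed

\end{document}
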